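\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\sep}{\mathsf{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\area}{area}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\begin{document}

\begin{abstract}
We construct a Morse complex for the area functional whose boundary operator counts mean curvature flows. For a generic metric of positive Ricci curvature on $S^3$, it is generated by the embedded minimal spheres and the empty set, and its homology is that of $\R P^4$. The flows being counted may pass through singularities. The construction rests on two further results. In every dimension, for a generic metric, the Morse index strictly decreases along eternal flows with cylindrical singularities between connected minimal hypersurfaces. In $3$-manifolds of positive Ricci curvature, long-time limits of flows with cylindrical singularities have multiplicity one.
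\end{abstract}

\title[Morse homology for minimal spheres]{Mean curvature flow and Morse homology for minimal spheres in the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This article concerns eternal solutions of the \emph{mean curvature flow}
\begin{equation}\label{MCF}
\partial_t x=\vec H \tag{MCF}
\end{equation}
in a closed Riemannian manifold, seen as the trajectories of the negative gradient flow of area. In finite dimensions, gradient trajectories recover the topology of the underlying space. Generically the Morse index drops along each of them, and counting those along which it drops by one gives the Morse complex. Our aim is to carry out this construction for the area of embedded spheres.

J. Chen and P. Gaspar \cite{CG1} used the parabolic Allen-Cahn equation to produce eternal Brakke flows from Clifford tori to equators in the round $S^3$; see \cite{CG2,Chen} for extensions. Their proofs use symmetry and the classification of minimal hypersurfaces of low area. As they point out, a gradient trajectory need not lower the index. In \cite{CG3} they ask when two minimal hypersurfaces can be connected by \eqref{MCF}, and Morse homology leads them to conjecture the existence of connections that lower the index. G. Smith \cite{Smith} developed a Morse homology for forced flows of convex spheres, and Maga\~no and Smith \cite{MS} found eternal flows of tori for nearly round metrics. Both of these works deal with smooth flows.

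Much more is known about the critical points. Marques, Montezuma and Neves \cite{MMN} proved Morse inequalities for area. After work of White \cite{W91} and Haslhofer-Ketover \cite{HK}, Wang and Zhou \cite{WZ} found four minimal spheres in any $3$-sphere which is bumpy or has positive Ricci curvature. These methods do not produce connecting flows, although such flows serve as a heuristic guide, for instance in \cite{CL}.\medskip

By a \emph{flow line} from a minimal hypersurface $S_-$ to another one $S_+$ we mean a nonconstant, unit-regular, integral Brakke flow $\{\Sigma_t\}_{t\in\R}$ which converges smoothly with multiplicity one to $S_\pm$ as $t\to\pm\infty$. Flow lines are counted modulo time translation, and $S_+=\emptyset$ means that the flow becomes extinct. \emph{Generic} means residual in the $C^\infty$ topology. We prove:

\begin{thm}\label{thm1}
Let $g$ be a generic metric of positive Ricci curvature on $S^3$. For $k\geq1$, let $C_k$ be the $\Z_2$-vector space generated by the embedded minimal spheres of index $k$, and let $C_0$ be generated by $\emptyset$. Then the number $n(S,S')$ of flow lines from a generator $S$ of $C_k$ to a generator $S'$ of $C_{k-1}$ is finite. The operator $\partial S=\sum_{S'}n(S,S')\,S'$ satisfies $\partial^2=0$, and
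\[H_*(C,\partial)\cong H_*(\R P^4;\Z_2).\]
\end{thm}

This gives connecting flows in the absence of any symmetry or pinching.

\begin{coro}\label{cor}
For $g$ as above, there are embedded minimal spheres $S_1,\dots,S_4$ with $\ind S_k=k$, and flow lines $S_4\to S_3\to S_2\to S_1$. Moreover, every embedded minimal sphere is one end of a flow line whose other end is a minimal sphere of adjacent index.
\end{coro}

Call a flow \emph{tame} if all its singularities are modeled on multiplicity one shrinking spheres or cylinders. The transversality behind Theorem \ref{thm1} holds for tame flows of any dimension and topology, with no curvature assumption. Throughout, initial and limiting hypersurfaces are closed and embedded, and initial ones bound open sets.

\begin{thm}\label{thm2}
Let $g$ be a generic metric on a closed manifold $M^{n+1}$, $n\geq2$. If there is a tame flow line from $S_-$ to $S_+$, where $S_\pm$ are connected and separating, then $\ind S_->\ind S_+$. If the indices differ by one, every tame flow line between them is transverse (see Section \ref{sec:index}).
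\end{thm}

Compactness comes from the next result. J. Chen and A. Sun \cite{ChenSun} showed that a flow can converge with multiplicity two as $t\to+\infty$, and conjectured that positive Ricci curvature prevents this; see also \cite{MramorSun}. We confirm their conjecture for tame flows of surfaces, and in particular for smooth ones.

\begin{thm}\label{thm3}
Let $\{\Sigma_t\}_{t\geq0}$ be a tame flow starting from a smooth surface in a closed $3$-manifold with $\Ric>0$. Unless it becomes extinct, it is smooth for large $t$, and every sequence $t_i\to+\infty$ has a subsequence along which $\Sigma_{t_i}$ converges smoothly, with multiplicity one, to an embedded minimal surface.
\end{thm}

\subsection*{Outline of the proof}

We first linearize a tame flow across its singular set, using the classification of ancient cylindrical flows by Bamler and Lai \cite{BL}. The barriers we use are time reparametrizations, an idea of Hershkovits and White \cite{HW}. Perturbations of flows through cylindrical singularities are also studied, for another purpose, in \cite{DHS}.

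Theorem \ref{thm2} is proved by Sard's theorem, as was done for reaction-diffusion equations in \cite{BP}. The difficulty is that a change of metric near a point affects the flow every time it passes through that point, and these effects could cancel. We perturb near a typical point of $S_+$. The early passages then contribute a smooth density, while the final approach to $S_+$ contributes a density which lives on one side of $S_+$ and vanishes there to finite order at most. Hence there is no cancellation.

For Theorem \ref{thm3} we take two ideas from the solution of the multiplicity one conjecture by Bamler and Kleiner \cite{BK}: the distance between nearby sheets is a supersolution, and the necks joining the sheets are negligible for the heat equation. (A different proof, for the first singular time in $\R^3$, is in \cite{SWX}.) We cut off the necks with a heat potential of $|A|^2$, and show that positive Ricci curvature keeps doubling the distance between sheets outside a set of small measure.

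Finally, the flows emanating from minimal spheres form a compact space. We show that its cohomology is the same for all metrics with $\Ric>0$, and that $(C,\partial)$ is its cellular complex.

\subsection*{Organization}
Section \ref{sec:prelim} collects the results that we quote. Section \ref{sec:lin} treats the linearized flow. Theorems \ref{thm2} and \ref{thm3} are proved in Sections \ref{sec:index} and \ref{sec:mult}, and Theorem \ref{thm1} and its corollary in Section \ref{sec:morse}.

\subsection*{Notation}
The following symbols are used repeatedly.

\begin{center}
\begin{tabular}{ll}
$\Sigma$, $\Sigma_t$, $\mu_t$ & spacetime support of a flow, its slices, and their measures.\\[2pt]
$\nu$, $A$, $H$ & unit normal, second fundamental form, and $\langle\vec H,\nu\rangle$.\\[2pt]
$\partial_t$, $\Delta$ & normal time derivative and Laplacian along a flow.\\[2pt]
$L$, $L^*$ & $\Delta+|A|^2+\Ric(\nu,\nu)$, and $\partial_t+L-H^2$.\\[2pt]
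$\cP_r(x,t)$ & the parabolic ball $B_r(x)\times(t-r^2,t+r^2)$.\\[2pt]
$\ell$, $\cC$ & regularity scale and set of model flows (Section \ref{sec:brakke}).\\[2pt]
$\cA_g$ & space of flows emanating from minimal spheres (Section \ref{sec:morse}).
\end{tabular}
\end{center}

\section{Preliminaries}\label{sec:prelim}

\subsection{Brakke flows and cylindrical singularities}\label{sec:brakke}

A point of a Brakke flow is \emph{regular} if the flow is smooth with multiplicity one in a spacetime neighborhood of it. A time is regular if all points at that time are. By a \emph{flow} we mean an integral Brakke flow, defined for all later times, whose points of Gaussian density one are regular.

The classical evolution of a smooth hypersurface extends to a flow \cite{I94}, with bounded area ratios by the monotonicity formula. Flows of bounded area, for smoothly converging metrics, subconverge to a flow. The supports converge, and the convergence is smooth near regular points of the limit \cite{W05,SW}; we call this last fact \emph{local regularity}. The \emph{regularity scale} $\ell(X)$ is the supremum of the $r\leq1$ such that the flow is regular with $|A|\leq1/r$ in $\cP_r(X)$. It is zero at singular points.

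\begin{defi}
A singular point is \emph{cylindrical} if some tangent flow there is a multiplicity one shrinking $S^k\times\R^{n-k}$, $1\leq k\leq n$. A flow is \emph{tame} if all its singular points are cylindrical. We write $\cC$ for the set of flows in $\R^{n+1}\times\R$ consisting of the empty flow, the static multiplicity one hyperplanes, and the flows whose blow-down is such a cylinder.
\end{defi}

By \cite{CIM}, a possibly singular shrinker with bounded area ratios which is close enough to a cylinder on a large ball is a cylinder. Thus, if one tangent flow or one blow-down is a cylinder, all of them are; see also \cite{CMi}. The case $n=2$ of the following classification goes back to \cite{CHH}.

\begin{thm*}[\cite{BL}]
The set $\cC$ is compact. Each nonflat member is smooth and convex with $H\neq0$ until it becomes extinct. It is a shrinking cylinder, a translating soliton, or an ancient oval times a Euclidean factor. In particular, its singular set lies in $V\times\{t_0\}$, for an affine subspace $V$ of dimension at most $n-1$.
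\end{thm*}

\subsection{Surfaces in three-manifolds}

Let $M^3$ be closed, orientable, and isometrically embedded in $\R^N$. Along a tame flow in $M$, the genus of the regular slices does not increase \cite{W26}. A properly embedded shrinker of genus zero in $\R^3$ is a plane, a sphere or a cylinder \cite{Brendle}. We also need Ilmanen's compactness theorem.

\begin{thm*}[{\cite[Theorems 2 and 3, Section 4]{I95}; see also \cite[Theorem 5.5]{Sun}}]
Let $\Gamma_i$ be smooth embedded surfaces of bounded genus and area ratios, either in $M$ or in dilations of $M$ converging to $\R^3$. Then
\begin{equation}\label{GB}
\int_{\Gamma_i\cap B_r}|A|^2\leq C_r\Big(1+\int_{\Gamma_i\cap B_{2r}}H^2\Big).
\end{equation}
If $\vec H\to0$ (respectively, $\vec H+x^\perp/2\to0$ in the case of dilations) in $L^2_{loc}$, then every varifold limit is a smooth properly embedded minimal surface (respectively, shrinker), with constant multiplicity on each component.
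\end{thm*}

If $\Ric>0$ on $S^3$, embedded minimal surfaces are unstable, and they are connected by Frankel's theorem. The embedded minimal spheres for a compact set of such metrics form a smoothly compact set \cite{CS}.

\subsection{The flow near a nondegenerate minimal hypersurface}\label{sec:local}

Generic metrics are bumpy: all closed minimal hypersurfaces are nondegenerate \cite{W17}. Let $S$ be nondegenerate, connected and of index $k$. It persists for nearby metrics $g$. For normal graphs over $S$, \eqref{MCF} is a quasilinear parabolic equation with a hyperbolic equilibrium, and the following facts are standard \cite{Lunardi,Henry,AN}.

\begin{enumerate}
\item[(S1)] The local unstable manifold is a small $k$-disk of smooth hypersurfaces. Its boundary $\{\Gamma(y,g):y\in S^{k-1}\}$ meets each nonconstant flow emanating from $S$ exactly once. The map $\Gamma$ is $C^1$, and depends only on the restriction of $g$ to a thin tubular neighborhood of $S$.
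\item[(S2)] The local stable manifold is $\{G(\cdot,g)=0\}$, for a $C^1$ map $G$ with values in $\R^k$. This map is a submersion in its first variable, and a local diffeomorphism on the unstable disk. Flows in the stable manifold depend on their data and on $g$ in a $C^1$ way, uniformly in time.
\item[(S3)] A nonconstant smooth flow converging to $S$ is the graph of $w=e^{-\mu t}(w_0+o(1))$, where $Lw_0=-\mu w_0$, $\mu>0$ and $w_0\not\equiv0$. Along it, the exponentially decaying solutions of $L^*\psi=0$ form a $k$-dimensional space. Each nonzero one is of the form $e^{-\lambda t}(\psi_0+o(1))$, where $L\psi_0=\lambda\psi_0$, $\lambda>0$ and $\psi_0\not\equiv0$. The errors tend to zero smoothly.
\end{enumerate}

\section{Linearization through singularities}\label{sec:lin}

In this section we show that tame flows can be perturbed and differentiated much as smooth flows can.

\subsection{The singular set}

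The first lemma is the Riemannian form of the mean convex neighborhood theorem, and its proof follows \cite{CHH,BL}.

\begin{lem}\label{blowup}
Let $\Sigma^i\to\Sigma$ be flows for metrics $g_i\to g$, and let $X$ be a cylindrical point of $\Sigma$. Every limit of blow-ups of $\Sigma^i$, with centers $X_i\to X$ and scales $r_i\to0$, belongs to $\cC$. Moreover, for large $i$, all singular points of $\Sigma^i$ in a fixed neighborhood of $X$ are cylindrical.
\end{lem}

\begin{proof}
Metrize the weak convergence of the measures $d\mu_t\,dt$. A self-shrinking member of $\cC$ is its own blow-down. By the compactness of $\cC$, local regularity and \cite{CIM}, there is $\e_0>0$ such that any flow with our area ratio bound which is self-shrinking for $t<0$ and $\e_0$-close to $\cC$ is empty, a hyperplane or a cylinder.

In a fixed chart around $X$, let $D_i(r)$ be the distance from $\cC$ to the blow-up of $\Sigma^i$ at $X_i$ with scale $r$. Define $D(r)$ likewise for $\Sigma$ and $X$. Then $D_i\to D$ locally uniformly, and $D(r)\to0$ as $r\to0$. Suppose that $D_i(r_i)>\e$ along a subsequence, where $0<\e<\e_0$. Fix $r_0$ with $D<\e/2$ on $(0,r_0]$, and let $s_i$ be the largest $r\leq r_0$ with $D_i(r)=\e$. Then $s_i\to0$. The blow-ups at scale $s_i$ subconverge to an ancient flow at distance $\e$ from $\cC$, whose blow-downs are within $\e$ of $\cC$. By the first paragraph this flow belongs to $\cC$, a contradiction.

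It follows that tangent flows of $\Sigma^i$ at points $X_i\to X$ are $\e_0$-close to $\cC$ for large $i$, which gives the last statement.
\end{proof}

In particular, a flow which is tame up to and including some time stays tame a little longer. If the $X_i$ are regular and $r_i=\ell(X_i)$, the limit is nonflat, by local regularity, and it is regular at the origin, where $H\neq0$. Therefore $|H|\to\infty$ at the singular set of a tame flow, and near this set
\begin{equation}\label{scale}
C^{-1}\leq\ell|H|\leq C,\qquad|\nabla^jA|\leq C_j|H|^{j+1}.
\end{equation}
These statements hold uniformly for flows converging to the given one.

\emph{For the rest of this section, $\Sigma$ is tame on $[a,b]$ and $\Sigma_a$ is smooth.}

\begin{lem}\label{structure}
\begin{enumerate}
\item[(i)] $\Sigma$ is a $C^1$ hypersurface of spacetime. Near a singular point it is a graph $t=u(x)$, and the singular points are the critical points of $u$.
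\item[(ii)] For each $\eta>0$, the set $\{\ell\leq r\}$ is covered by $C_\eta r^{1-n-\eta}$ parabolic balls of radius $r$. Hence $\{|H|\geq\Lambda\}$ has $d\mu_t\,dt$-measure at most $C_\eta\Lambda^{\eta-3}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $(x_i,t_i)\neq(y_i,s_i)$ be points of $\Sigma$ tending to a singular point. We claim that $|t_i-s_i|=o(d(x_i,y_i))$. If not, a blow-up limit at $(x_i,t_i)$ with scales $r_i=|t_i-s_i|^{1/2}$ contains the spatial origin at two different times, so it is a hyperplane. Then $r_i=o(\ell_i)$, where $\ell_i=\ell(x_i,t_i)\to0$. Both points thus lie on one smooth sheet moving with speed at least $c/\ell_i$, and $d(x_i,y_i)\geq c|t_i-s_i|/\ell_i$. This is a contradiction.

So $\Sigma$ is locally a Lipschitz graph over a relatively closed set $E$. No open ball disjoint from $E$ can touch $E$, because $H\neq0$ at the regular points, and the tangent flow at a singular point sweeps out $\R^{n+1}$. Hence $E$ is a full neighborhood. By the claim, $du=0$ at singular points. Elsewhere $|du|=1/|H|$, so $du$ is continuous.

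(ii) This is a simple case of the covering argument of \cite{CHN}. Given $\theta\in(0,1)$, there are $r_0$ and $K$ such that, for $r\leq r_0$, each set $\{\ell\leq r/K\}\cap\cP_r(Y)$ is covered by $C_n\theta^{1-n}$ parabolic balls of radius $\theta r$. Indeed, along a sequence of counterexamples with $r\to0$ and $K\to\infty$, the rescaled sets would accumulate only on the singular set of a member of $\cC$, which lies in some $V\times\{t_0\}$ with $\dim V\leq n-1$. Now choose $\theta$ with $C_n\leq\theta^{-\eta}$ and iterate. The measure bound follows, since a parabolic ball of radius $r$ has measure at most $Cr^{n+2}$.
\end{proof}

Cutting off with a function of $|H|/\Lambda$, whose time derivative is $O(\Lambda^2)$, we see that \emph{equality holds in Brakke's inequality} for tame flows. If $n=2$, part (ii) also shows that almost every time is regular. By (i), $\Sigma$ bounds an open set in spacetime, since $\Sigma_a$ bounds one in $M$. So $\nu$ can be chosen globally.

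\subsection{Stability}

Fix a smooth vector field $Z$ on spacetime which is transverse to $\Sigma$, points to the side of $\nu$, equals $\pm\partial/\partial t$ near the singular set, and is tangent to $M$ near $t=a$. Let $\varphi_r$ be its flow. For a constant $K$, define $\sigma$ near $\Sigma$ by
\[\sigma(\varphi_r(x,t))=re^{-Kt},\qquad(x,t)\in\Sigma.\]

\begin{lem}\label{barrier}
There are $K$, $C$ and $\delta_0>0$ with the following property. Let $\|g'-g\|_{C^1}\leq\delta\leq\delta_0$, and let $\Sigma'$ be a $g'$-flow which is tame on $[a,b']$, where $b'\leq b$. If $\Sigma'_a\subset\{|\sigma|\leq\delta\}$, then $\Sigma'\subset\{|\sigma|\leq C\delta\}$ up to time $b'$.
\end{lem}

\begin{proof}
Consider the normal speed minus the mean curvature of $N_\e=\{\sigma=\e\}$, at the images of regular points. Away from the singular set, this quantity is $\e(\partial_t-L)(e^{Kt}\xi)+O(\e^2)$, where $\xi>0$ is the normal variation generated by $Z$. We take $K$ so large that $(\partial_t-L)(e^{Kt}\xi)>0$ there. Near the singular set, $N_\e$ is $\Sigma$ with time reparametrized by $t\mapsto t\pm\e e^{Kt}$, and the quantity is $\e Ke^{Kt}|H|(1+O(\e))$. Replacing $g$ by $g'$ changes it by at most $C\delta(1+|A|)$. By \eqref{scale}, it still has the sign of $\e$ when $C\delta<|\e|\leq\e_0$, for suitable $C$ and $\e_0$.

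Suppose that $\Sigma'$ first reaches $\{|\sigma|=|\e|\}$ at a point $Y\in N_\e$, for such an $\e$. Assume first that $Y$ is the image of a regular point of $\Sigma$. Then $Y$ is not regular for $\Sigma'$, by the maximum principle. Nor is it singular, since a shrinking cylinder does not lie on one side of a hyperplane through the origin.

So $Y$ is the image of a singular point. A blow-up of $N_\e$ at $Y$ is then $\{t=-\theta Q(x)\}$, where $Q$ is a quadratic form of rank $k+1$ with nonzero eigenvalues $\frac1{2k}$. Here $\theta=1+|\e|Ke^{Kt}$ if $\Sigma'$ lies to the past of $N_\e$, and $\theta=1-|\e|Ke^{Kt}$ if it lies to the future. A static hyperplane through the origin meets both sides of this set at negative times. Hence the tangent flow of $\Sigma'$ is a cylinder $\{t=-Q'(x)\}$, where $Q'$ has rank $k'+1$ and nonzero eigenvalues $\frac{1+O(\delta)}{2k'}$ with respect to $g$.

In the first case $Q'\geq\theta Q$. Comparing ranks gives $k'\geq k$. Comparing the largest eigenvalues gives $k'<k$, if $C$ is large. In the second case $Q'\leq\theta Q$, and we get both $k'\leq k$ and $k'>k$. So there is no such $Y$.
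\end{proof}

\begin{prop}\label{stable}
Let $\Sigma^i$ be flows for metrics $g_i\to g$, whose initial hypersurfaces converge to $\Sigma_a$ in $C^2$. Then $\Sigma^i\to\Sigma$ on $[a,b]$, and $\Sigma^i$ is tame there for large $i$. In particular, $\Sigma$ is the only flow starting from $\Sigma_a$ on this interval.
\end{prop}

\begin{proof}
A subsequential limit $\Sigma'$ agrees with $\Sigma$ for a short time. If they agree on $[a,c)$, then they have the same densities and backward tangent flows at time $c$. So $\Sigma'$ is tame slightly past $c$, and there $\Sigma'\subset\Sigma$, by Lemma \ref{barrier} with $\delta=0$. Both are $C^1$ hypersurfaces with the same slice at time $c$, so they agree slightly past $c$. Thus $\Sigma'=\Sigma$, and Lemma \ref{blowup} shows that $\Sigma^i$ is tame.
\end{proof}

\subsection{The linearized equation}

If the metric varies in a direction $h$, the linearization of \eqref{MCF} on the regular part of $\Sigma$ is
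\begin{equation}\label{lin}
(\partial_t-L)\phi=f_h,\qquad f_h=\tfrac{d}{ds}\big|_{s=0}\langle\vec H_{g+sh},\nu\rangle_g.
\end{equation}
Let $\chi=\beta|H|+1-\beta\geq1$, where $\beta$ is a spacetime cutoff which equals $1$ near the singular set and is supported where $|H|>1$. Since $(\partial_t-L)H=0$, the function $(\partial_t-L)\chi$ is bounded. Also $|f_h|\leq C\|h\|_{C^1}\chi$. We call a smooth function $\phi$ on the regular part \emph{admissible} if $\phi/\chi$ is bounded.

\begin{lem}\label{maxp}
Let $\phi$ be admissible, with $|\phi|\leq\chi$ at time $a$ and $|(\partial_t-L)\phi|\leq\chi$. Then $|\phi|\leq C\chi$, where $C$ is uniform for flows and metrics near $\Sigma$ and $g$. In particular, an admissible solution of \eqref{lin} is determined by its initial value.
\end{lem}

\begin{proof}
Consider $\pm\phi-e^{K(t-a)}\chi$, where $K$ depends only on the bound for $(\partial_t-L)\chi$. It is enough to show that an admissible $v$ with $(\partial_t-L)v\leq0$ and $v(\cdot,a)\leq0$ is nonpositive.

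We claim that $\psi=\chi^{-\alpha}$ satisfies $L^*\psi\leq C\psi$ for some $\alpha>0$. Near the singular set,
\[\frac{L^*\psi}{\psi}=|A|^2-H^2-\alpha\frac{\partial_tH+\Delta H}{H}+\alpha(\alpha+1)\frac{|\nabla H|^2}{H^2}+\Ric(\nu,\nu).\]
Consider the compact set of pointed blow-up limits at the regularity scale. They are convex, so $|A|^2\leq H^2$. Where equality holds, $A$ has rank one. The strong maximum principle then splits off $\R^{n-1}$, so the limit is the shrinking $S^1\times\R^{n-1}$, on which the terms containing $\alpha$ add up to $-\alpha H^2$. By compactness, the right side without the Ricci term is negative on all limits if $\alpha$ is small. The claim follows.

Let $\zeta_\Lambda$ be a cutoff function of $\chi/\Lambda$ which is $1$ for $\chi\leq\Lambda$ and $0$ for $\chi\geq2\Lambda$. Since $v_+$ is a subsolution, \eqref{scale} gives
\[\frac{d}{dt}\int v_+\psi\zeta_\Lambda\,d\mu_t\leq\int v_+L^*(\psi\zeta_\Lambda)\,d\mu_t\leq C\int v_+\psi\zeta_\Lambda\,d\mu_t+C\Lambda^{3-\alpha}\mu_t(\chi\geq\Lambda).\]
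By Lemma \ref{structure}(ii) with $\eta<\alpha$, the time integral of the last term tends to $0$ as $\Lambda\to\infty$. Gronwall's inequality yields $v_+=0$.
\end{proof}

\begin{prop}\label{C1}
Suppose that $b$ is a regular time. In any finite-dimensional $C^1$ family of smooth initial hypersurfaces and metrics through $(\Sigma_a,g)$, the slice at time $b$ is a $C^1$ function of the parameters. Its derivative is $\phi(\cdot,b)$, where $\phi$ is the admissible solution of \eqref{lin} with the corresponding data. This derivative depends continuously on $\Sigma_a$, $g$ and the data.
\end{prop}

\begin{proof}
Take a one-parameter family $\Sigma^s$. By Proposition \ref{stable}, over each compact subset of the regular part, $\Sigma^s$ is the normal graph of a function $w_s$ which tends to $0$ smoothly. Lemma \ref{barrier} gives $\limsup_{s\to0}|w_s/s|\leq C\chi$, locally uniformly. By parabolic estimates, $w_s/s$ subconverges smoothly to an admissible solution of \eqref{lin}. By Lemma \ref{maxp} this solution is unique, so the derivative exists.

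If the base flows, metrics and data converge, the corresponding solutions satisfy a uniform bound $|\phi_i|\leq C\chi_i$, again by Lemma \ref{maxp}. Every subsequential limit is then admissible, and so equals $\phi$. Hence the partial derivatives are continuous.
\end{proof}

\section{Index change along flow lines}\label{sec:index}

Let $S_\pm$ be distinct, connected, nondegenerate minimal hypersurfaces, with $k=\ind S_-\geq1$ and $l=\ind S_+$. We use (S1) for $S_-$, with a tubular neighborhood whose closure does not contain $S_+$, and (S2) for $S_+$. Let $\Sigma^{y,g}$ be the flow emanating from $S_-$ with $\Sigma^{y,g}_0=\Gamma(y,g)$.

Suppose that $\Sigma=\Sigma^{y_0,g_0}$ is a tame flow line to $S_+$, and choose $T$ such that $\Sigma_T$ lies in the local stable manifold. By Propositions \ref{stable} and \ref{C1}, the map
\[F(y,g)=G(\Sigma^{y,g}_T,g)\in\R^l\]
is defined near $(y_0,g_0)$, and it is $C^1$ on finite-dimensional families. We call $\Sigma$ \emph{transverse} if $D_yF(y_0,g_0)$ is onto. This does not depend on $T$, and it implies $k-1\geq l$. We begin by choosing a place to perturb the metric.

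\begin{lem}\label{typical}
No slice of $\Sigma$ contains an open subset of $S_+$. For almost every $x\in S_+$, each point of $\Sigma$ of the form $(x,t)$ is regular and has $H\neq0$.
\end{lem}

\begin{proof}
By Lemma \ref{structure}(ii), the projection of the singular set to $M$ is $\mathcal H^n$-null. Near a regular point at which $\Sigma_t$ is tangent to $S_+$, the flow is the graph over $S_+$ of a function $u$. Since $S_+$ is minimal,
\begin{equation}\label{height}
u_t=a^{ij}u_{ij}+b^iu_i+cu,
\end{equation}
with smooth coefficients and $(a^{ij})>0$.

We first show that $u(\cdot,t)$ never vanishes to infinite order. If it did, it would vanish locally \cite{AV}. Limits of regular points with $H=0$ are regular, so all of $S_+$ would be a smooth component of $\Sigma_t$. By backward uniqueness and the same remark, $S_+$ would be a component of all earlier slices. This contradicts $S_+\neq S_-$, and proves the first statement.

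Where $\Sigma_t$ is transverse to $S_+$, the set $\Sigma\cap(S_+\times\R)$ is a smooth $n$-manifold. Its points with $H=0$ are the critical points of the projection to $S_+$, and Sard's theorem applies to them.

It remains to show that, for $d\geq2$, the set where $u$ vanishes to order exactly $d$ in $(x,t)$ is $\mathcal H^n$-null. This set is covered by smooth hypersurfaces $\{z=0\}$, where $z$ is a derivative of $u$ of order $d-1$ and $dz\neq0$. Suppose it has a point of density in one of them. At that point, all derivatives of $u$ of order less than $d$ vanish to infinite order along $\{z=0\}$. So the formal Taylor series of $u$ is $z^d$ times a unit. Reading \eqref{height} modulo $z^{d-1}$, we find that $z$ divides $a^{ij}z_iz_j$. By positivity, $z$ divides each $z_i$. Then $z^d$ divides the right side of \eqref{height}, while the left side has order $d-1$ because $z_t\neq0$. This is a contradiction.
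\end{proof}

\begin{prop}\label{onto}
The derivative of $\rho\mapsto F(y_0,e^{2\rho}g_0)$ at $0\in C^\infty(M)$ is onto.
\end{prop}

\begin{proof}
For $h=2\rho g_0$ we have $f_h=-n\,\partial_\nu\rho-2\rho H$. Let $\phi$ be the corresponding variation of the flow, and let $\psi$ be a decaying solution of $L^*\psi=0$ on $[T,\infty)$. Consider the quantity
\begin{equation}\label{pair}
\int_{\Sigma_T}\psi\phi+\int_T^\infty\!\!\int_{\Sigma_t}\psi f_h.
\end{equation}
It does not change when $T$ is increased. As a linear function of $(\phi(\cdot,T),h)$ it vanishes on $\ker DG$, because $\phi$ is then bounded, by (S2). By (S3) and backward uniqueness, we obtain in this way $l$ independent linear functions, so they span the annihilator of $\ker DG$. Thus, if the proposition fails, there is $\psi\neq0$ for which \eqref{pair} vanishes for all $\rho$.

By Lemma \ref{typical}, $\Sigma$ is not eventually constant. Let $w,w_0,\mu,\psi_0,\lambda$ be as in (S3), and let $z$ be the signed distance to $S_+$. Choose an open set $U\subset S_+$, away from the neighborhood of $S_-$, on which $|w_0|\geq c>0$. We may assume that $w_0>0$ on $U$ and, increasing $T$, that $w>0$ on $U$ for $t\geq T$. Pick $x\in U$ as in Lemma \ref{typical}. Over a small ball $B$ around $x$, the part of $\Sigma$ with $t\leq T$ is a finite union of smooth graphs $t=u_j(\cdot)$, with $0<u_j<T$. The part with $t\geq T$ lies in $\{z>0\}$. From now on $\rho$ is supported in $B$, so that $\phi(\cdot,0)=0$.\smallskip

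\noindent\textbf{Claim.} The first term in \eqref{pair} equals $\int_B\mathcal D\rho$, for a smooth function $\mathcal D$.\smallskip

Consider the admissible functions $\phi$ on $[0,T]$ with $\phi(\cdot,0)=0$ such that $f=(\partial_t-L)\phi$ has compact support in the regular part of $\Sigma\cap\{0<t<T\}$. By Lemma \ref{maxp}, the functional $f\mapsto\int_{\Sigma_T}\psi\phi$ is well defined and bounded by $C\sup|f|$. By the Hahn-Banach theorem it is given by a measure on the regular part. This measure annihilates $(\partial_t-L)\phi$ for every compactly supported $\phi$, so it has a smooth density. The claim follows by integrating by parts on each of the graphs $t=u_j$.\smallskip

If $\rho$ is supported in $\{z<0\}$, the second term in \eqref{pair} is zero. Hence $\mathcal D=0$ on $\{z<0\}$, and $\mathcal D$ vanishes to infinite order on $S_+$. Now take, in Fermi coordinates $(x',z)$,
\[\rho_\delta=\delta\,\eta(z/\delta)\,\beta(x'),\]
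where $\beta$ is supported near $x$, and $\eta\in C_c^\infty(\R)$ is even and nonincreasing on $[0,\infty)$, with $\eta(0)=1$. The first term in \eqref{pair} is $O(\delta^m)$ for every $m$. The integrand of the second is supported in $t\geq\mu^{-1}\log(1/\delta)-C$. Set $\gamma=\lambda/\mu$ and substitute $r=e^{-\mu t}w_0/\delta$. By dominated convergence,
\[\delta^{-\gamma}\int_T^\infty\!\!\int_{\Sigma_t}\psi f_h\ \longrightarrow\ \pm\frac n\mu\int_{S_+}\psi_0\,\beta\,w_0^{-\gamma}\cdot\int_0^\infty r^{\gamma-1}\eta'(r)\,dr.\]
The last integral is negative, and $\psi_0$ does not vanish on any open set. So the limit is nonzero for a suitable $\beta$, and \eqref{pair} does not vanish for small $\delta$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may restrict to bumpy metrics. The ends of a flow line are distinct, since area decreases, and $k\geq1$. It suffices to show that, generically, every tame flow line with $k\leq l+1$ is transverse.

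By Propositions \ref{C1} and \ref{onto}, there are a finite-dimensional space $E\subset C^\infty(M)$, a compact neighborhood $Y$ of $y_0$ and an open neighborhood $\mathcal U$ of $g_0$ such that the derivative of $F$ in the conformal directions $E$ is onto near $Y\times\mathcal U$. For $g\in\mathcal U$, the zeros of $(y,\rho)\mapsto F(y,e^{2\rho}g)$ with $\rho\in E$ small form a $C^1$ manifold of dimension $\dim E+k-1-l\leq\dim E$. In this range Sard's theorem holds for $C^1$ maps. So almost every $\rho$ is a regular value of the projection to $E$, which means that all zeros of $F(\cdot,e^{2\rho}g)$ in $Y$ are transverse.

The set of $g\in\mathcal U$ with a nontransverse zero in $Y$ is therefore relatively closed and nowhere dense. By second countability, countably many choices of $S_\pm$, $T$, $Y$ and $\mathcal U$ account for all tame flow lines with $k\leq l+1$.
\end{proof}

\section{Limit flows and multiplicity one}\label{sec:mult}

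In this section $M^3\subset\R^N$ is closed and orientable. We treat finite and infinite time together. In $\R^3$, part (a) below is due to Bamler and Kleiner \cite{BK}.

\begin{prop}\label{mult}
Let $\Sigma$ start from a smooth surface and be tame on $[0,T)$.
\begin{enumerate}
\item[(a)] If $T<\infty$, every tangent flow at time $T$ is a smooth shrinker of multiplicity one.
\item[(b)] If $T=\infty$ and $\Ric>0$, every limit of time translates $\{\Sigma_{t_i+t}\}_t$, with $t_i\to\infty$, is empty or a static smooth minimal surface of multiplicity one.
\end{enumerate}
\end{prop}

\subsection{The distance between sheets}

At a regular point $(p,t)$, consider the double cone of vectors $v\in T_pM\setminus\{0\}$ making an angle at most $\pi/4$ with the normal line. Let
\[\sep(p,t)=\min\{|v|: v\text{ is in the cone and }\exp_pv\in\Sigma_t\}\in(0,\infty].\]
This is a variant of the separation function of \cite{BK}. It is lower semicontinuous.

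\begin{lem}\label{super}
Suppose that $\Ric\geq\kappa$. At a point where $\sep$ is small, in terms of the geometry of $M$, and is attained in the interior of the cone, we have $(\partial_t-\Delta)\sqrt\sep\geq\frac\kappa2\sqrt\sep$ in the viscosity sense.
\end{lem}

\begin{proof}
Let $q=\exp_pv$, where $v$ is a minimizing vector in the interior. If $(q,t)$ is singular, its tangent cylinder shows that $\sep$ is smaller by $c\sqrt\tau$ at times $t-\tau$ along the normal trajectory of $p$. No smooth function then touches $\sqrt\sep$ from below, and there is nothing to prove.

So let $q$ be regular. The geodesic $\gamma$ from $q$ to $p$ is normal to $\Sigma_t$ at $q$. Choose parallel orthonormal fields $E_1,E_2\perp\gamma'$ such that $T_p\Sigma_t$ is spanned by $e_1=E_1$ and $e_2=\cos\theta\,E_2+\sin\theta\,\gamma'$, where $0\leq\theta\leq\pi/4$. Map the sheet through $p$ to the sheet through $q$ by $e_i\mapsto E_i$ in normal coordinates, and extend this map in time along normal trajectories. Let $\bar\sep$ be the distance from a point to its image. It is smooth, and $\bar\sep\geq\sep$ with equality at $(p,t)$.

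At this point $|\nabla\bar\sep|=\sin\theta$ and $\partial_t\bar\sep=\langle\vec H(p),\gamma'\rangle-\langle\vec H(q),\gamma'\rangle$. The second variation of length, with fields interpolating linearly between $E_i$ and $e_i$, gives
\[\Delta\bar\sep\leq\partial_t\bar\sep-\int_\gamma\Ric(\gamma',\gamma')+\frac{(1-\cos\theta)^2}{\sep}+C\,\sep\,(1-\cos\theta).\]
For $\theta\leq\pi/4$ and $\sep$ small, the last two terms add up to at most $\sin^2\theta/(2\sep)$. Thus $(\partial_t-\Delta)\bar\sep\geq\kappa\bar\sep-|\nabla\bar\sep|^2/(2\bar\sep)$, which is the desired inequality for $\sqrt{\bar\sep}$.
\end{proof}

\subsection{Proof of Proposition \ref{mult}}

Fix a large $R$. We define flows $\Sigma^j$, a compact region $W$ containing two slabs $E,E'$, and a weight $\omega$ with $\omega'=-\kappa\omega/2$.

In case (a), $\Sigma^j$ is the parabolic dilation of $\Sigma$ by $R^j$ about the given point at time $T$. We take $\kappa=-1$, which bounds the Ricci curvature from below for large $j$, and
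\[W=\bar B_R\times[-2,-R^{-2}],\quad E=\bar B_R\times[-2,-1],\quad E'=\bar B_1\times[-2R^{-2},-R^{-2}],\quad\omega=e^{(t+2)/2}.\]
In case (b), $\Sigma^j_t=\Sigma_{jR+t}$. We take $\kappa>0$ with $\Ric\geq\kappa$, and
\[W=M\times[0,R+1],\quad E=M\times[0,1],\quad E'=M\times[R,R+1],\quad\omega=e^{-\kappa(t-1)/2}.\]
In both cases $\omega\geq1$ on $E$, and passing from $\Sigma^j$ to $\Sigma^{j+1}$ carries $E'$ to $E$.

On a fixed compact neighborhood of $W$, contained in $\{t<0\}$ in case (a), let $e_j$ be the measure $|\vec H-x^\perp/2t|^2d\mu_t\,dt$ in case (a), and $H^2d\mu_t\,dt$ in case (b). Its mass $m_j$ tends to $0$, by Huisken's formula or by the monotonicity of area. By \eqref{GB}, the measure $\alpha_j=|A|^2d\mu_t\,dt$ on the same set has bounded mass. By Ilmanen's theorem, the limits of $\Sigma^j$ are smooth shrinkers or static minimal surfaces, with multiplicity. As they are self-similar or static, they include all the limits in the statement.\medskip

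\noindent\emph{Step 1: a small potential.} Let $\Phi(x,t)=t^{-1}e^{C_0t-|x|^2/4t}$ for $t>0$, and $\Phi=0$ for $t\leq0$. In $\R^N$, the surfaces move by mean curvature plus a bounded normal vector $\vec b$. So, for $C_0$ large, along $\Sigma^j$ we have
\[(\partial_t-\Delta)\Phi=\Big(C_0+\frac{|x^\perp|^2}{4t^2}-\frac{\langle\vec b,x^\perp\rangle}{2t}\Big)\Phi\geq0,\]
and the same holds for all translates of $\Phi$. By the area ratio bounds, these translates have bounded integrals over the slices, on bounded time intervals.

Let $\mathcal Z_j$ be the set of $Y\in W$ such that $e_j(\cP_r(Y))>\sqrt{m_j}\,r^2$ for some $r>0$. By Vitali's lemma, it is covered by balls $\cP_{5r_k}(y_k,t_k)$ with $\sum r_k^2\leq\sqrt{m_j}$. Given $\e>0$, set
\[\upsilon_j=\e\alpha_j+C\sum_kr_k^2\,\delta_{(y_k,\,t_k-50r_k^2)},\qquad U_j=\Phi*\upsilon_j,\]
where $C$ is such that $U_j\geq3$ on $\mathcal Z_j$. The function $U_j$ is lower semicontinuous. For large $j$, its integral over each slice in $W$ is at most $C\e$.\medskip

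\noindent\emph{Step 2: the potential is large near the necks.}\smallskip

\noindent\textbf{Claim.} There is $c=c(\e)>0$ such that the following holds for large $j$. Each $Y\in\Sigma^j\cap W$ with $U_j(Y)\leq2$ is regular, satisfies $\ell\geq c\min\{\sep,1\}$, and has a neighborhood in which every minimizing vector of length at most $c$ lies in the interior of the cone.\smallskip

At a cylindrical point each small dyadic scale contributes a definite amount to $\Phi*\alpha_j$, so $U_j=\infty$ there. If one of the other two assertions fails, there are points $Y_j$, along a subsequence, at which it fails with constants $c_j\to0$. Then $\lambda_j=\min\{\ell(Y_j),\sep(Y_j)\}\to0$. Blow up at $Y_j$ with scale $\lambda_j$.

Since $Y_j\notin\mathcal Z_j$, we have $\iint H^2\to0$ on compact sets. By Brakke's equality and Ilmanen's theorem, the slices subconverge, locally uniformly in time, to one smooth embedded minimal surface $V\subset\R^3$ with multiplicity. The potential $\Phi*\alpha_j$ is scale invariant up to the factor $e^{C_0t}$. So the lower semicontinuity of $\int|A|^2$ \cite{Hut} gives
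\[\int_0^\infty\!\!\int_V|A|^2\,t^{-1}e^{-|x|^2/4t}\,dt\leq2/\e.\]
The left side diverges unless $A\equiv0$. Hence $V$ is a union of parallel planes.

The rescaled flows have bounded curvature in $\cP_1$, and $\sep\geq1$ at the origin. So the plane through the origin has multiplicity one, and the convergence is smooth along all of it. There is another plane, since otherwise $\ell(Y_j)/\lambda_j$ and $\sep(Y_j)/\lambda_j$ would both tend to infinity. Consequently $\sep(Y_j)\leq C\lambda_j$, and the minimizing vectors at points within $o(\lambda_j)$ of $Y_j$ become normal to the surface. This rules out both failures and proves the claim.\smallskip

Decrease $c$ so that Lemma \ref{super} applies when $\sep\leq c$. The points of $\Sigma^j\cap W$ which are singular, or have no neighborhood as in the Claim, form a compact subset of $\{U_j>2\}$. Mollifying $\upsilon_j$, we obtain a smooth supersolution $\tilde U_j\geq0$ which exceeds $1$ on this compact set. Its integral over each slice is still at most $C\e$.\medskip

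\noindent\emph{Step 3: iteration.} Let $\Theta=R^{-2}(|x|^2+5(t+2))$ in case (a), and $\Theta=0$ in case (b). It is a supersolution in $W$ for large $j$. For $h>0$, define on $\Sigma^j\cap W$
\[v=\big(1-\omega\sqrt{\sep/h}-\tilde U_j-\Theta\big)_+.\]
There is $h_0=h_0(\e,R)\leq1$ such that, for $h\leq h_0$, we have $\sep\leq c$ wherever $v>0$. By Lemma \ref{super}, $v$ is then a viscosity subsolution of the heat equation, and so also a distributional one. It vanishes near the singular set, and in case (a) it extends by zero outside $B_R$. The weighted monotonicity formula gives
\begin{equation}\label{meanvalue}
v\leq C_1\iint_{\Sigma^j\cap E}v\qquad\text{almost everywhere on }\Sigma^j\cap E',
\end{equation}
where $C_1$ is independent of $\e$, $h$ and $j$.

Fix $0<\eta<1/(2C_1)$. Let $Q_j(h)$ be the statement that $\Sigma^j\cap E\cap\{\sep<h\}$ has measure at most $\eta$. Assume $Q_j(h)$, with $h\leq h_0$ and $j$ large. Since $v=0$ on $E\cap\{\sep\geq h\}$, \eqref{meanvalue} gives $v\leq1/2$ on $E'$. There we also have $\Theta\leq1/8$, and $\tilde U_j\leq1/8$ outside a set of measure $C\e$. Outside this set, $\sep\geq h/(16\omega^2)$.

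In case (a), $\omega\leq e$, and passing to $\Sigma^{j+1}$ multiplies $\sep$ by $R$. In case (b), $\omega^{-2}\geq e^{\kappa(R-1)}$ on $E'$. So if $R$ was chosen large, and $\e$ is small in terms of $R$ and $\eta$, then
\[Q_j(h)\ \Longrightarrow\ Q_{j+1}(2h)\qquad\text{for }h\leq h_0\text{ and }j\geq j_0.\]
Since $\sep>0$ almost everywhere, $Q_{j_0}(h)$ holds for some $h>0$. Hence $Q_j(h_0)$ holds for all large $j$.

By the Claim, we get $\sep\geq h_0$ and $\ell\geq ch_0$ on $\Sigma^j\cap E$, outside a set of measure $2\eta$. A limit of such points has multiplicity one. As $\eta$ is arbitrary, each limit flow has multiplicity one almost everywhere in $E$. This proves (b). It also proves (a), because every component of a shrinker meets $B_R$, by comparison with the shrinking sphere. \qed\medskip

Theorem \ref{thm3} follows from part (b) and local regularity. Part (a) has the following consequence.

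\begin{coro}\label{genus0}
The flow starting from a finite union of disjoint embedded spheres is tame for all time, and its regular slices are unions of spheres.
\end{coro}

\begin{proof}
Suppose the flow is tame on $[0,T)$, with $T<\infty$. Its regular slices have genus zero \cite{W26}. By Proposition \ref{mult}(a) and local regularity, so do the tangent flows at time $T$. By \cite{Brendle}, all singular points at time $T$ are cylindrical, so the flow is tame past $T$.
\end{proof}

\section{The Morse complex and proof of main results}\label{sec:morse}

From now on $M=S^3$ and $\Ric>0$. All flows are tame, and their regular slices are unions of spheres. Each flow carries a \emph{side}, that is, one of the two open subsets of spacetime that it bounds. The empty flow also has two sides. We topologize flows by the weak convergence of $d\mu_t\,dt$ and the $L^1_{loc}$ convergence of sides, and we write $\tau_t$ for the time shift. Cohomology is Alexander-Spanier cohomology with $\Z_2$ coefficients.

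Let $\cA_g$ be the space of such flows on $\R$ which are either empty, or converge smoothly to a minimal sphere along some sequence of times $t_i\to-\infty$. We first determine its cohomology, for every $g$ with $\Ric>0$.

\subsection{Compactness}

By Hamilton's theorem \cite{Ham}, there is a path $g_s$, $s\in[0,1]$, of metrics with $\Ric>0$ from $g$ to a metric of constant curvature $1$. Write $\cA_s=\cA_{g_s}$, and let $\cF_s$ be the space of $g_s$-flows on $(0,\infty)$. Let $\cF$ be the space of pairs $(s,\Sigma)$ with $\Sigma\in\cF_s$.

\begin{lem}\label{compact}
The space $\bigcup_s\{s\}\times\cA_s$ is compact. If $x_i\to x$ in $\cF$ and $t_i\to\infty$, then $\tau_{t_i}x_i$ subconverges to an element of this space.
\end{lem}

\begin{proof}
Let $\mathcal K$ consist of $\emptyset$ and of the embedded spheres whose area, $|\nabla A|$ and inverse normal injectivity radius are at most $C$ in the round metric. Its $C^2$ closure $\bar{\mathcal K}$ is compact. By \cite{CS}, we can choose $C$ so that all minimal spheres of all $g_s$ satisfy these bounds strictly.

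By Corollary \ref{genus0} and Theorem \ref{thm3}, each flow in $\cF$, and each flow starting in $\bar{\mathcal K}$, is eventually empty or satisfies the bounds strictly. Proposition \ref{stable} and compactness then give $T_0$ such that, for all $s$, if $\Sigma_t\in\mathcal K$ then $\Sigma_{t'}\in\mathcal K$ for some $t'\in[t+1,t+T_0]$.

So the flows in $\cA_s$ visit $\mathcal K$ in every time interval of length $T_0$. For large $i$, so do the $x_i$ after a fixed time. By Proposition \ref{stable}, the sequences in question subconverge to tame flows on $\R$ which visit $\bar{\mathcal K}$ in every such interval. The area of such a limit is bounded and monotone. Hence its translates by visiting times tending to $-\infty$ subconverge to a flow of constant area starting in $\bar{\mathcal K}$. That flow is empty or a minimal sphere, so the limit belongs to some $\cA_s$.
\end{proof}

\subsection{Continuation to the round metric}

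\begin{prop}\label{sphere}
For every metric $g$ on $S^3$ with $\Ric>0$, we have $H^*(\cA_g)\cong H^*(S^4)$.
\end{prop}

\begin{proof}
Let $\cB_s\subset\cF_s$ be the set of restrictions of flows in $\cA_s$, and let $\cB\subset\cF$ be the union of these sets. It is compact. The space $\cA_s$ is the inverse limit of the maps $\tau_1\colon\cB_s\to\cB_s$, which are homotopic to the identity. So $H^*(\cA_s)\cong H^*(\cB_s)$.

For an open set $U\supset\cB$, let $V=\{x:\tau_tx\in U\text{ for all }t\geq0\}$. This set is forward invariant and contains $\cB$. By Lemma \ref{compact}, it is open and every orbit enters it. A partition of unity gives a continuous function $t(x)$ with $\tau_{t(x)}x\in V$. Hence the inclusion of $V_s=V\cap\cF_s$ in $\cF_s$ is a homotopy equivalence. The same construction inside $\cF_s$ gives a basis of neighborhoods of $\cB_s$ with this property. By tautness, restriction induces isomorphisms
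\begin{equation}\label{taut}
H^*(\cF_s)\cong H^*(V_s)\cong H^*(\cB_s).
\end{equation}

We compare different values of $s$ by changing the metric only at regular times. Cover $\cF$ by open sets $O_\alpha$ such that a closed interval $J_\alpha\subset(0,1)$ consists of regular times for all flows in $O_\alpha$. Let $\pi_\alpha$ be a subordinate locally finite partition of unity. Let $c_\alpha(t)$ increase smoothly from $0$ to $1$ within $J_\alpha$, and put $c_x=\sum\pi_\alpha(x)c_\alpha$. Given $x=(s,\Sigma)$ and $s'$, consider the solution of \eqref{MCF} for the time-dependent metric
\[g_s+c_x(t)(g_{s'}-g_s)\]
which agrees with $\Sigma$ near $t=0$. Locally in $x$, finitely many intervals $J_\alpha$ are involved. We use the classical theory on these intervals, and Proposition \ref{stable} between them. It follows that this solution exists and depends continuously on $(x,s')$ in a neighborhood of $\{s'=s\}$. Shifting it by time $1$ defines $R_{s'}(x)\in\cF_{s'}$, with $R_s(x)=\tau_1x$.

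Since $\cB$ is compact, there are $V$ as above and $\delta>0$ such that, for $|s-s'|<\delta$, the map $R_{s'}$ is defined on $V_s$ and sends $\cB_s$ into $V_{s'}$. Moving $s'$ to $s$, we see that
\[R_s\circ R_{s'}\colon\cB_s\to V_{s'}\to\cF_s\]
is homotopic to $\tau_2$, and so to the inclusion. By \eqref{taut}, $H^*(\cB_s)$ injects into $H^*(\cB_{s'})$. By symmetry, the Betti numbers of $\cA_s$ do not depend on $s$.

For the round metric, the minimal spheres are the equators \cite{Alm}. By Lemma \ref{compact}, a nonempty flow in $\cA_1$ is smooth for very negative times, and its area tends to $4\pi$. By Choi and Mantoulidis \cite{CM}, it is a static equator or a shrinking sphere of latitude. So the elements of $\cA_1$ have sides $\{\langle x,v\rangle>ce^{2t}\}$, where $(v,c)\in S^4\subset\R^4\times\R$. This identifies $\cA_1$ with $S^4$.
\end{proof}

\subsection{Counting flow lines}

\begin{proof}[Proof of Theorem \ref{thm1}]
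Let $g$ be bumpy and satisfy Theorem \ref{thm2}. By Corollary \ref{genus0} and Proposition \ref{stable}, every flow line from a minimal sphere is tame.

The shift is a continuous flow on the compact metrizable space $\cA=\cA_g$. Its rest points are the minimal spheres and $\emptyset$, each with its two sides, and there are finitely many of them. The \emph{degree} of a rest point is its index, or $0$ for $\emptyset$. The continuous function $\int e^{-|t|}\area(\Sigma_t)\,dt$ strictly decreases along all other orbits. Hence every orbit joins two rest points, and sequences of orbits subconverge to broken orbits. By Theorem \ref{thm2}, and since minimal spheres are unstable, the degree drops along every nonconstant orbit.

Let $\cA^k$ be the set of flows emanating from rest points of degree at most $k$. By (S1) and Proposition \ref{stable}, the flows emanating from a rest point $p$ of degree $k$ form a continuous injective image of $\R^k$. If the parameter tends to infinity, the orbits break, so all limits lie in $\cA^{k-1}$. Thus $\cA^k$ is compact, and $\cA^k\setminus\cA^{k-1}$ is a disjoint union of open $k$-cells, one for each $p$. Therefore $H^*(\cA^k,\cA^{k-1})$ is concentrated in degree $k$, and these groups form a cochain complex computing $H^*(\cA)$. We now identify its differential, as is done in finite dimensions \cite{Sal}.

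Fix a rest point $q$ of degree $k-1$. Let $Y$ be $\cA^k$ minus the rest points of degree $k$, and let $Z\subset Y$ be the set of flows converging to $q$. It consists of $q$ and of orbits coming from rest points of degree $k$. These orbits cannot break, so they form a compact set, and $Z$ is closed in $Y$. They are also isolated. Indeed, by transversality, the other orbits near a given one miss the local stable manifold of $q$. They leave a neighborhood of $q$ close to its unstable manifold, so their area falls below that of $q$. Hence the number $n(p,q)$ of orbits from $p$ to $q$ is finite.

Choose a continuous function $\theta$ on $Y$ such that, for $\Sigma\in Z$ and $t\geq\theta(\Sigma)$, the slice $\Sigma_t$ lies in the local stable manifold of $q$. On a neighborhood of $Z$ in $Y$, define
\[f(\Sigma)=G(\Sigma_{\theta(\Sigma)},g)\in\R^{k-1}.\]
Then $f^{-1}(0)=Z$. Pull back the generator of $H^{k-1}(\R^{k-1},\R^{k-1}\setminus0)$ by $f$. By excision we get a class in $H^{k-1}(Y,Y\setminus Z)$, and hence a class $u\in H^{k-1}(Y,\cA^{k-2})$. By (S2), its restriction to $(\cA^{k-1},\cA^{k-2})$ is the basis element corresponding to $q$.

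By naturality, the coefficient of $p$ in the differential of this element is the value of $u$ on a small sphere around $p$ in its cell. This value is the sum of the local degrees of $f$ at its zeros on the sphere. Near each zero we can deform $\theta$ to a constant, so the local degree is odd, by transversality. The coefficient is therefore $n(p,q)$ modulo $2$.

Dualizing, we conclude that the rest points generate a chain complex $\tilde C$ with $\partial p=\sum n(p,q)\,q$. By Proposition \ref{sphere}, $H_*(\tilde C)\cong H_*(S^4;\Z_2)$. The exchange of sides $\iota$ acts freely on the generators and commutes with $\partial$, and the quotient is $(C,\partial)$. So $\partial^2=0$ on $C$. The exact sequence $0\to C\xrightarrow{1+\iota}\tilde C\to C\to0$ gives
\[\cdots\to H_k(C)\to H_k(\tilde C)\to H_k(C)\xrightarrow{\ U\ }H_{k-1}(C)\to H_{k-1}(\tilde C)\to\cdots.\]
Since $C$ is finite-dimensional, descending induction shows that $H_k(C)=0$ for $k\geq5$. Exactness then gives $H_4(C)=\Z_2$, and shows that $U\colon H_k(C)\to H_{k-1}(C)$ is an isomorphism for $1\leq k\leq4$.
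\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Choose a side for each generator of $C$. The map $U$ is induced by $p\mapsto\sum_qn(p,\iota q)\,q$, where $q$ runs over the chosen rest points. Since $U^4\neq0$, some product of four consecutive entries of this matrix is nonzero. This gives the chain $S_4\to S_3\to S_2\to S_1$.

Next, let $p$ be a rest point of degree $k\geq1$ which is not joined to any sphere of adjacent index. Then $p+\iota p$ is a cycle. (If $k=1$, this is because $\partial p$ is a sum of two generators of degree $0$, and so is $\iota$-invariant.) Neither $p$ nor $\iota p$ appears in a boundary, so $H_k(\tilde C)\neq0$ and $k=4$. But then $p$ and $\iota p$ are independent in $H_4(\tilde C)=\Z_2$, which is impossible.
\end{proof}

\subsection{Final remarks}

Apart from the computation in the round metric, genus zero is used only to ensure that flows are tame. Flows of positive genus can develop other singularities, robustly in one-parameter families \cite{ChuSun}, and Theorem \ref{thm2} says nothing about those. For this reason we do not obtain a complex containing the tori of \cite{CG1}, and the conjecture of \cite{CG3} about all min-max widths is not settled here. Positive Ricci curvature is needed for Theorem \ref{thm3}, by the examples of \cite{ChenSun}. A Morse complex for arbitrary generic metrics would have to account for flows converging to stable surfaces with multiplicity.

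\end{document}
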